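\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\def\p{\partial}
\def\m{\mathfrak{m}}
\def\A{\mathcal{A}}
\def\R{\mathbb{R}}
\def\M{\mathbb{M}}
\def\Sh{\Sigma_{_H}}
\def\Vol{\operatorname{Vol}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}

\title[Rigidity of the Bartnik mass]{Rigidity of the Bartnik mass in all dimensions, with or without a horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a connected open region of zero Bartnik mass embeds isometrically in Euclidean space. This proves Bartnik's strict positivity conjecture, in its form for open regions, in every dimension and with no spin assumption. We also show that a region whose Bartnik mass equals the Penrose bound of its horizon embeds in a Schwarzschild manifold. No mass minimizing extension is assumed to exist.
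\end{abstract}

\maketitle

\section{Introduction}

This paper determines the regions on which the positive mass theorem (PMT) and the Riemannian Penrose inequality (RPI) are quasi-locally sharp. Let $n\ge3$, let $\omega$ be the area of the unit $(n-1)$-sphere, and put
$$\mu(A)=\tfrac12\left(A/\omega\right)^{\frac{n-2}{n-1}}.$$
For $m>0$, the Schwarzschild manifold $\M_m$ is the set $\{|x|^{n-2}\ge m/2\}$ with the metric $(1+\frac m2|x|^{2-n})^{4/(n-2)}g_0$, where $g_0$ is the Euclidean metric. We set $\M_0=\R^n$.

Let $(\Omega^n,g)$ be a connected smooth Riemannian manifold, in general incomplete, whose boundary $\Sh$ is compact and minimal. We allow $\Sh=\emptyset$. An \emph{extension} of $\Omega$ is a one-ended asymptotically flat manifold $M$ of nonnegative scalar curvature, with $\p M=\Sh$, that contains $\Omega$ isometrically as an open subset. It is \emph{horizon-free} if it has no closed minimal hypersurface in its interior. For $n\ge8$, locally area minimizing boundaries with singularities count as minimal hypersurfaces. The Bartnik mass \cite{Ba,HI} is
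$$\m_B(\Omega)=\inf\{\m(M): M \text{ is a horizon-free extension of }\Omega\},$$
where $\m$ is the ADM mass. The PMT and the RPI give $\m_B(\Omega)\ge\mu(|\Sh|)$.

\begin{theo}\label{thm-main}
Let $n\ge3$ and $m=\mu(|\Sh|)$. Then $\m_B(\Omega)=m$ if and only if $\Omega$ embeds isometrically in $\M_m$, with $\Sh$ mapped onto $\p\M_m$. In particular, a region without boundary has zero Bartnik mass if and only if it is isometric to an open subset of $\R^n$.
\end{theo}

The PMT and the RPI are used as stated in Theorem \ref{thm-input}. For $n\le7$ they are classical. For $n\ge8$ we rely on the recent preprints \cite{BW,BZ}.

Our first motivation is Bartnik's conjecture \cite{Ba} that his mass is positive unless the region lies in Euclidean space. Our second is a theorem of Lu and Miao \cite{LM}. They showed, for $n\le7$, that if a compact region and an exterior glued along a corner achieve equality in the RPI, then both are parts of $\M_m$. For quasi-local mass one needs such a statement without an optimal exterior, since the infimum over extensions need not be attained \cite{AJ}.

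Passing to an infimum can destroy rigidity. Mantoulidis and Schoen \cite{MS} showed that every strictly stable minimal $2$-sphere, round or not, bounds extensions of mass arbitrarily close to the Penrose bound. By Theorem \ref{thm-main}, this flexibility is lost once any neighborhood of the horizon is held fixed.

\begin{coro}
If $\Sh\ne\emptyset$ is not a single round sphere, then there is $\epsilon>0$, depending only on $\Omega$, such that every horizon-free extension has mass at least $\mu(|\Sh|)+\epsilon$.
\end{coro}

We also treat the extensions used in \cite{LM}. Let $\bar\Omega$ be compact and connected, with nonnegative scalar curvature and boundary $\Sh\sqcup\Sigma$. Suppose $\Sh$ is empty, or is minimal and strictly outer-minimizing in $\bar\Omega$. Bray's outer mass $\m_{out}(\bar\Omega)$ \cite{B} is the infimum of $\m(N)$ over one-ended asymptotically flat manifolds $N$ of nonnegative scalar curvature whose boundary is outer-minimizing and isometric to $\Sigma$, with $H_N\le H_\Omega$. Both mean curvatures are computed with the normal pointing toward infinity.

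\begin{theo}\label{thm-outer}
Let $m=\mu(|\Sh|)$. If $\m_{out}(\bar\Omega)=m$, then $\Omega=\bar\Omega\setminus\Sigma$ embeds isometrically in $\M_m$, with $\Sh$ mapped onto $\p\M_m$. If $n=3$, then $\m_{out}(\bar\Omega)=m$ if and only if $\bar\Omega$ is isometric to the region of $\M_m$ enclosed by $\p\M_m$ and a smooth embedded outer-minimizing surface.
\end{theo}

We do not prove the last assertion for $n\ge4$. We also leave open the problem in which the interior varies as well, that is, the case of equality between Bray's inner and outer masses.

Here is the idea of the proof. Extensions of almost zero mass have no evident compactness, so we study only their Green's functions. If $G$ is the Green's function with pole at a point of $\Omega$, the conformal factor $1+tG$ creates a small black hole there and adds exactly $2t$ to the mass. The RPI bounds the area of this black hole. The bound keeps $G$ from diverging, rules out curvature when $n\ge6$, and makes the constant term of $G$ nonpositive. The PMT at the pole then forces the limit of $G$ to be the Euclidean Green's function on all of $\Omega$. Its single-valuedness gives an isometric immersion, and its finiteness away from the pole gives injectivity. The case of a horizon is reduced to this one by doubling.

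We close with earlier work. In dimension three, Huisken and Ilmanen \cite{HI} proved that zero Bartnik mass implies local flatness. Anderson and Jauregui \cite{AJ} obtained an isometric immersion, and showed that the closure of the region need not embed. Dong and Song \cite{DS} proved the stability of the three-dimensional PMT and applied it to Bartnik's conjecture, so we claim no novelty for the case $n=3$, $m=0$ of Theorem \ref{thm-main}. Dong \cite{D} proved the corresponding stability of the three-dimensional RPI. These stability proofs use the inequality of \cite{BKKS}, which is special to dimension three. We need it only for the last assertion of Theorem \ref{thm-outer}. Our metric perturbation is that of Schoen and Yau \cite{SY}. The analysis at the pole parallels the work of Aubin and Schoen on the Yamabe problem (see \cite{LP}). The doubling is due to Bunting and Masood-ul-Alam \cite{BM} and Bray \cite{B}, and the passage from the RPI to the mass-capacity inequality follows \cite{B,LM}.

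\section{Rigidity of PMT on a fixed open set}

Asymptotically flat manifolds are connected and complete, with finitely many ends and integrable scalar curvature $R$. In each end $g-g_0\in C^{2,\alpha}_{-\tau}$ with $\tau>\frac{n-2}2$. From now on the condition $R\ge0$ allows corners along compact hypersurfaces that satisfy the mean curvature condition of \cite{Mi}. Write
$$g[U]=U^{\frac4{n-2}}g,\qquad \kappa=\tfrac{n-2}{4(n-1)},\qquad \ell=\tfrac{2(n-1)}{n-2}.$$
The metric $g[U]$ has $R\ge0$ if $-\Delta U+\kappa RU\ge0$, and its area element is $U^\ell$ times that of $g$. If $U=1+b|x|^{2-n}+\cdots$ in an end, then $\m(g[U])=\m(g)+2b$. Our conformal factors solve elliptic equations across the corners, so they preserve the corner condition. We use standard facts on sets of finite perimeter from \cite{Ma}.

\begin{theo}[PMT and RPI]\label{thm-input}
Let $X$ be asymptotically flat with $R\ge0$. Suppose $\p X$ is compact, possibly empty, with nonpositive mean curvature with respect to the normal pointing into $X$. Then the mass of any end is at least $\mu(A)$, where $A\ge0$ is the infimum of the areas of hypersurfaces separating this end from $\p X$ and from the other ends.
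\end{theo}

For smooth metrics this is the PMT \cite{SY,S,BW} if there is nothing to separate. Otherwise it is the RPI \cite{B,BL,BZ}, applied outside the outermost minimizing enclosure. Corners are removed by the smoothing of \cite{Mi} (see also \cite{MM}), under which the metrics converge uniformly and the masses converge.

Throughout this section, $(X_j,g_j)$ is a sequence of asymptotically flat manifolds without boundary, with $R\ge0$, with one distinguished end and at most one other end. Let $w_j$ be the harmonic function that tends to $1$ in the distinguished end and to $0$ in the other end. Thus $w_j=1$ if there is only one end. Let $(D,g)$ be a connected smooth manifold contained isometrically in every $X_j$, as an open set disjoint from the corners. Put $h_j=g_j[w_j]$. We call a subset of $X_j$ \emph{inner} if it misses a neighborhood of infinity in the distinguished end.

\begin{prop}\label{prop-flat}
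Suppose that
\begin{enumerate}
\item[(a)] $w_j\to w>0$ locally uniformly on $D$;
\item[(b)] $\limsup\m(h_j)\le0$ in the distinguished end;
\item[(c)] for each ball $B\Subset D$, the $h_j$-perimeters of inner sets containing $B$ have a positive lower bound, uniformly for large $j$.
\end{enumerate}
Then $D$, with the metric $h=g[w]$, embeds isometrically in $\R^n$. Moreover, for each compact $K\subset D$ there is $C_K$ such that, for large $j$,
\be\label{eq-poincare}
\int_K f^2\le C_K\int_{X_j}|\nabla f|^2\qquad\text{for all } f\in C_c^\infty(X_j).
\ee
\end{prop}

Given $p\in D$, let $G_j$ be the Green's function of $\Delta_{g_j}$ that vanishes at infinity, normalized by $G_j\sim d_g(\cdot,p)^{2-n}$ at $p$. We begin with two lemmas.

\begin{lemm}\label{lem-ricci}
Assume \eqref{eq-poincare}. Suppose that either
\begin{enumerate}
\item[(i)] $U_j=w_j$, or there are two ends and $U_j=1-w_j$; or
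\item[(ii)] $U_j=G_j$, and for each function $f$ harmonic near $p$, the metric $g[G_j+f]$ has an asymptotically flat end at $p$, of mass $\m(g[G_j])+2f(p)$.
\end{enumerate}
Let $\m_j$ be the mass of $g_j[U_j]$ in the end where $U_j\to1$, respectively at $p$. Let $D'=D$ in case (i) and $D'=D\setminus\{p\}$ in case (ii). If $\limsup\m_j\le0$ and $U_j\to U>0$ locally uniformly on $D'$, then $g[U]$ is Ricci flat on $D'$.
\end{lemm}

\begin{proof}
Let $g^s$ be a smooth family of metrics on $D$ and $P_s$ a smooth family of functions, with $g^0=g$, $P_0=0$. Suppose $g^s-g$ and $P_s$ are supported in a compact set $K\subset D'$. Extend $g^s$ by $g_j$ to $X_j$, and let $Q_s$ be the bilinear form of $L_s=-\Delta_{g^s}+P_s$. The difference $\delta Q=Q_s-Q_0$ is an integral over $K$.

Let $\dot H^1$ be the completion of $C_c^\infty(X_j)$ in the Dirichlet norm. By \eqref{eq-poincare}, $Q_s\ge\frac12Q_0$ on $\dot H^1$ for $|s|\le s_0$, with $s_0$ independent of $j$. Hence there is $f\in\dot H^1$ with
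$$Q_s(f,\phi)=-\delta Q(U_j,\phi)\quad\text{for all }\phi\in\dot H^1,\qquad Q_s(f,f)\le Cs^2,$$
where $C$ is independent of $j$. The function $U_j+f$ is annihilated by $L_s$, away from the pole in case (ii). Its negative part lies in $\dot H^1$ and vanishes by coercivity, so $U_j+f>0$. In the same way there is $Z>0$ with $L_sZ=0$ that tends to $1$ in every end.

Let $b$ be the coefficient of $|x|^{2-n}$ in $f$ in the relevant end in case (i), and let $b=f(p)$ in case (ii). Green's formula gives
$$(n-2)\omega\, b=-\int U_j\,\Delta_{g_j}f=-\delta Q(U_j+f,U_j)=-\delta Q(U_j,U_j)+Q_s(f,f).$$
Suppose $P_s\le\kappa R(g^s)$. For $\sigma>0$ the metric $g^s[U_j+f+\sigma Z]$ is then asymptotically flat with $R\ge0$. Applying Theorem \ref{thm-input} and letting $\sigma\to0$, we get $\m_j+2b\ge0$. Letting $j\to\infty$ gives
\be\label{eq-dq}
\delta Q(U,U)\le Cs^2 .
\ee

First take $g^s=g$ and $P_s=s\kappa\chi R(g)$, where $0\le\chi\le1$ is a cutoff function and $s>0$. Then \eqref{eq-dq} shows that $R(g)=0$ on $D'$. Next take $g^s=g+sk$, with $k$ compactly supported in $D'$, and $P_s=\kappa R(g^s)$ on $D'$. Now $\delta Q(U,U)$ is $\kappa$ times the total scalar curvature of $g^s[U]$ over $K$. Since \eqref{eq-dq} holds for both signs of $s$, the Einstein tensor of $g[U]$ vanishes.
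\end{proof}

\begin{lemm}\label{lem-conf}
If $h$ and $f^{-2}h$ are Ricci flat on a connected manifold, where $f>0$, then $\nabla^2f=\lambda h$ and $|\nabla f|^2=2\lambda f$ for a constant $\lambda$.
\end{lemm}

\begin{proof}
This is classical. The conformal change formula reads
$$(n-2)\nabla^2f+\left(\Delta f-(n-1)f^{-1}|\nabla f|^2\right)h=0 .$$
Thus $\nabla^2f=\lambda h$ for a function $\lambda$, and substitution gives $|\nabla f|^2=2\lambda f$. As $h$ is Ricci flat, $d\lambda=\operatorname{div}\nabla^2f=d\Delta f=n\,d\lambda$. Hence $\lambda$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-flat}]
Fix $p\in D$. Let $(r,\theta)$ be geodesic polar coordinates of $h$ on a small ball $B_{4\rho}\Subset D$ centered at $p$, with volume element $J\,dr\,d\theta$. The function
$$\Gamma_j=\frac{G_j}{w_j(p)\,w_j}$$
is $h_j$-harmonic away from $p$, and is asymptotic to $d_{h_j}(\cdot,p)^{2-n}$ at $p$.

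\medskip
\noindent\emph{Step 1. A small black hole at $p$.}
For $t>0$, let $A_{j,t}$ be the infimum of the $h_j[1+t\Gamma_j]$-perimeters of inner sets containing a neighborhood of $p$. By Green's formula, $G_j=w_j(p)|x|^{2-n}+\cdots$ in the distinguished end. So $h_j[1+t\Gamma_j]$ has mass $\m(h_j)+2t$.

Apply Theorem \ref{thm-input} to the larger metric
$$g_j\big[w_j+tG_j/w_j(p)+\sigma(1-w_j)\big],\qquad\sigma>0,$$
outside a tiny ball about $p$, whose boundary has negative mean curvature. Letting $\sigma\to0$ gives $\mu(A_{j,t})\le\m(h_j)+2t$. By (b),
\be\label{eq-upper}
\limsup_{j\to\infty}A_{j,t}\le\omega\,(4t)^{\ell/2}.
\ee

We claim that, for small $t$ and then large $j$, it suffices to use subsets of $B_{2\rho}$ in the definition of $A_{j,t}$. Let $E$ be an almost minimizing set. Its $h_j$-perimeter is small by \eqref{eq-upper}. By the relative isoperimetric inequality, one of $E\cap B_{3\rho}$ and $B_{3\rho}\setminus E$ has small volume. In the second case, $E\cup B_r$ has small $h_j$-perimeter for some $r\in(\rho,2\rho)$, contrary to (c). Hence $v(r)=\Vol(E\cap B_{3\rho}\setminus B_r)$ is small.

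By Harnack's inequality, the ratio of any two values of $1+t\Gamma_j$ on $B_{3\rho}\setminus B_\rho$ is bounded independently of $j$ and $t$. Suppose that replacing $E$ by $E\cap B_r$ increases the weighted perimeter for almost every $r\in(\rho,2\rho)$. Then $v>0$ on this interval, and
$$-v'(r)=|E\cap\p B_r|\ge c\,P(E;B_{3\rho}\setminus \bar B_r)\ge c'\,v(r)^{\frac{n-1}n}.$$
Integration gives a positive lower bound for $v(\rho)$, a contradiction for small $t$. This proves the claim.

Almost every radial geodesic crosses the boundary of a subset of $B_{2\rho}$ that contains a neighborhood of $p$. The radial projection to the unit sphere has Jacobian at most $1/J$. Therefore, as $j\to\infty$,
\be\label{eq-rays}
A_{j,t}\ge(1-o(1))\int_{S^{n-1}}\min_{0<r\le2\rho}(1+t\Gamma_j)^\ell J\;d\theta .
\ee

\medskip
\noindent\emph{Step 2. The Green's functions are bounded, and $h$ is Ricci flat.}
Suppose $\min_{\p B_{3\rho}}\Gamma_j\to\infty$ along a subsequence. The maximum principle gives $\Gamma_j\ge a_j+cr^{2-n}$ on $B_{2\rho}$, with $a_j\to\infty$. Then
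$$(t\Gamma_j)^\ell J\ge t^\ell(4ca_jr^{2-n})^{\ell/2}J\ge c't^\ell a_j^{\ell/2},$$
which contradicts \eqref{eq-upper} and \eqref{eq-rays}. By Harnack's inequality, $G_j$ is locally bounded on $D\setminus\{p\}$, uniformly in $j$.

It follows that the harmonic functions $G_j-G_1$ are uniformly bounded near $p$. For a large fixed $L$, the function $\min(G_j,L)$ has Dirichlet energy $(n-2)\omega L$. Its negative Laplacian is a positive measure $\nu_j$ of mass $(n-2)\omega$, with bounded density on the hypersurface $\{G_j=L\}\subset B_\rho$, which is smooth uniformly in $j$. Thus $|\int f\,d\nu_j|\le C\|\nabla f\|_{L^2(X_j)}$ for $f\in C_c^\infty(X_j)$. Together with the Poincar\'e and trace inequalities on a connected smooth domain $D_0\Subset D$ containing $K\cup B_{2\rho}$, this gives \eqref{eq-poincare}. By Lemma \ref{lem-ricci}(i), $h$ is Ricci flat.

Pass to a subsequence with $G_j\to G$, and put $\Gamma=G/(w(p)w)$. Then $\Gamma_j/\Gamma\to1$ uniformly on $B_{2\rho}\setminus\{p\}$, so \eqref{eq-upper} and \eqref{eq-rays} give
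$$\int_{S^{n-1}}\min_{0<r\le2\rho}(1+t\Gamma)^\ell J\;d\theta\le\omega\,(4t)^{\ell/2}$$
for small $t$. The function $(1+tr^{2-n})^\ell r^{n-1}$ has its unique minimum at $r=t^{1/(n-2)}$. Since $\Gamma\sim r^{2-n}$ and $J\sim r^{n-1}$, the minimum above is attained at a radius $r_t(\theta)=(1+o(1))\,t^{1/(n-2)}$, uniformly in $\theta$ as $t\to0$. Using $(1+t\Gamma)^2\ge4t\Gamma$, we obtain
\be\label{eq-key}
\frac1\omega\int_{S^{n-1}}\big(\Gamma^{\frac{n-1}{n-2}}J\big)(r_t(\theta),\theta)\,d\theta\le1 .
\ee

\medskip
\noindent\emph{Step 3. The expansion at the pole.}
As $h$ is Ricci flat, the standard expansion of the volume element is
$$J=r^{n-1}\big(1-q(\theta)r^4+O(r^5)\big),\qquad q(\theta)=\tfrac1{180}\,|\mathrm{Rm}_p(\cdot,\theta)\theta|^2 .$$
Let $\bar q$ be the average of $q$. The function $\gamma=\Gamma-r^{2-n}$ is $o(r^{2-n})$ and satisfies
\be\label{eq-gamma}
\Delta_h\gamma=-4(n-2)\,q(\theta)\,r^{4-n}+O(r^{5-n}).
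\ee

Suppose $n\ge7$. Solve $\Delta_{S^{n-1}}\beta-4(n-6)\beta=-4(n-2)q$. The average of $\beta$ is $\frac{n-2}{n-6}\bar q$. The Laplacian of $\gamma-\beta r^{6-n}$ is $O(r^{5-n})$, so $\gamma=\beta r^{6-n}+o(r^{6-n})$. Hence
$$\Gamma^{\frac{n-1}{n-2}}J=1+\left(\tfrac{n-1}{n-2}\beta-q\right)r^4+o(r^4).$$
The coefficient of $r^4$ has average $5\bar q/(n-6)$, so \eqref{eq-key} forces $\bar q=0$.

Suppose $n=6$. Solving $\Delta_{S^5}\beta=-16(q-\bar q)$, we find in the same way that $\gamma=4\bar q\log(1/r)+O(1)$. Hence
$$\Gamma^{5/4}J=1+5\bar q\,r^4\log(1/r)+O(r^4),$$
and again $\bar q=0$. Thus $\mathrm{Rm}_p=0$ when $n\ge6$. Since $p$ was arbitrary, $h$ is flat in these dimensions.

In every dimension we now have
$$\gamma=\alpha+o(1),\qquad J=r^{n-1}\big(1+o(r^{n-2})\big)$$
for a constant $\alpha$. For $n\le5$ this follows from \eqref{eq-gamma}, and for $n\ge6$ from flatness. Consequently
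$$\Gamma^{\frac{n-1}{n-2}}J=1+\tfrac{n-1}{n-2}\alpha r^{n-2}+o(r^{n-2}),$$
and \eqref{eq-key} gives $\alpha\le0$.

\medskip
\noindent\emph{Step 4. The Green's function is Euclidean.}
We recall the computation of the mass of a stereographic projection \cite[Sections 6 and 9]{LP}. If $h$ is flat, or if $n\le5$ and $h$ is Ricci flat, then $h[\Gamma]$ is asymptotically flat at $p$ in inverted normal coordinates, with mass $2\alpha$. Indeed, in the second case $h_{ab}=\delta_{ab}+O(r^2)$ and $2>\frac{n-2}2$. The metric $h$ itself contributes nothing to the mass integral, because $h_{ab}x^b=x^a$ and $\sum_ah_{aa}=n+O(r^4)$.

The same formula holds after a function harmonic near $p$ is added to $\Gamma$. Since $g[G+f]=h[w(p)\Gamma+f/w]$, this metric has mass $2w(p)^2\alpha+2f(p)$ whenever $f$ is $g$-harmonic near $p$. Now $G_j-G$ is harmonic and tends to zero, and $\alpha\le0$. So Lemma \ref{lem-ricci}(ii) shows that $h[\Gamma]$ is Ricci flat on the connected set $D\setminus\{p\}$.

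Apply Lemma \ref{lem-conf} to $f_p=\Gamma^{2/(2-n)}$. Since $f_p\sim r^2$, the constant $\lambda$ is $2$. The function $f_p$ is bounded near $p$ and has constant Laplacian, so it is smooth across $p$. We have found, for every $p\in D$, a smooth function on $D$ with
\be\label{eq-fp}
\nabla^2f_p=2h,\qquad f_p(p)=0,\qquad f_p>0\ \text{ on }D\setminus\{p\}.
\ee

\medskip
\noindent\emph{Step 5. The embedding.}
Integrating along geodesics shows that $f_{p'}=d_h(\cdot,p')^2$ on a normal ball about $p'$. The functions $f_p-f_{p'}$ have parallel differentials on $D$, and these differentials span $T^*_pD$ as $p'$ varies near $p$. Suitable linear combinations $F^1,\dots,F^n$ therefore have parallel orthonormal differentials. So $F:(D,h)\to\R^n$ is an isometric immersion.

For any $p$, the function $f_p-|F-F(p)|^2$ has zero Hessian and vanishes to first order at $p$. Hence it vanishes on $D$. By \eqref{eq-fp}, $F$ is injective. An injective local diffeomorphism is an embedding.
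\end{proof}

\section{Proof of Theorem \ref{thm-main} and Theorem \ref{thm-outer}}

Let $M$ be an extension of $\Omega$, possibly with corners outside $\Omega$. For a bounded set $E\subset M$ of finite perimeter, let $\A(E)$ be its perimeter in the interior of $M$ plus the area of the part of $\Sh$ not covered by its trace. This is the perimeter of $E$ together with the region behind $\Sh$, and $\p E$ will denote the boundary of that union. We say that a sequence of extensions $M_j$ is \emph{nondegenerate} if
\begin{itemize}
\item $\A(E)\ge|\Sh|$ for all such $E\subset M_j$; and
\item whenever $E_j\subset M_j$ and $\A(E_j)\to|\Sh|$ along a subsequence, $E_j\cap\Omega\to\emptyset$ in $L^1_{loc}(\Omega)$ along it.
\end{itemize}
Both theorems will be deduced from the following one.

\begin{theo}\label{thm-seq}
If $\Omega$ has a nondegenerate sequence of extensions $(M_j,g_j)$ with $\m(g_j)\to m=\mu(|\Sh|)$, then $\Omega$ embeds isometrically in $\M_m$, with $\Sh$ mapped onto $\p\M_m$.
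\end{theo}

\begin{proof}
If $\Sh=\emptyset$, this is Proposition \ref{prop-flat} with $X_j=M_j$ and $w_j=1$. So let $m>0$. Let $\psi_j$ be harmonic on $M_j$, with $\psi_j=1$ on $\Sh$ and $\psi_j=C_j|x|^{2-n}+\cdots$ at infinity. Since $0\le\psi_j\le1$, a subsequence converges smoothly on compact subsets of $\Omega$, up to $\Sh$. We claim that
\be\label{eq-cap}
\liminf C_j\ge m .
\ee

Fix $\epsilon>0$, and a collar of $\Sh$ on which $\psi_j\ge1-\epsilon$ for all $j$. For $t>0$, the boundary has negative mean curvature in $g_j[1+t\psi_j]$. In computing the least enclosing area for this metric, we need only consider sets with $\A(E)\le(1+t)^\ell|\Sh|$. If $t$ is small and $j$ is large, nondegeneracy and lower semicontinuity of perimeter show that the part of $\p E$ in the collar has area at least $(1-\epsilon)|\Sh|$. Hence
$$\int_{\p E}(1+t\psi_j)^\ell\ge\A(E)+\ell t\int_{\p E}\psi_j\ge\big(1+\ell t(1-\epsilon)^2\big)|\Sh| .$$
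Theorem \ref{thm-input} gives
$$\m(g_j)+2tC_j\ge m\big(1+\ell t(1-\epsilon)^2\big)^{2/\ell}.$$
Letting $j\to\infty$, then $t\to0$, then $\epsilon\to0$ proves \eqref{eq-cap}.

Let $X_j$ be the double of $M_j$ across $\Sh$. The corner condition holds because $\Sh$ is minimal. The function $w_j$ equals $1-\psi_j/2$ on $M_j$ and $\psi_j/2$ on the reflected copy. We apply Proposition \ref{prop-flat} with $D=\Omega\setminus\Sh$. Condition (a) holds, with $w\ge\frac12$. Condition (b) follows from \eqref{eq-cap}, since $\m(h_j)=\m(g_j)-C_j$.

Suppose (c) fails. As $w_j\ge\frac12$ on $M_j$, we obtain bounded sets $E_j\subset M_j$ that contain $B$ and whose perimeter in the interior of $M_j$ tends to zero along a subsequence. Take a compact connected smooth domain in $\Omega$ containing $B$ and a collar of $\Sh$. By the relative isoperimetric and trace inequalities on this domain, the area of $\Sh$ not covered by $E_j$ tends to zero. Then $\A(E_j)\to0$, contrary to $\A(E_j)\ge|\Sh|$.

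We thus obtain an isometric embedding $F:(D,h)\to\R^n$, together with \eqref{eq-poincare}. The forms $dF^a$ are parallel and $h$ is smooth up to $\Sh$, so $F$ extends smoothly to $\Omega$.

By reflection, the mass of $g_j[1-w_j]$ in the second end is also $\m(g_j)-C_j$. The limit $1-w$ equals $\frac12$ on $\Sh$, so it is positive on $D$. Lemma \ref{lem-ricci}(i) shows that
$$g[1-w]=f^{-2}h,\qquad\text{where } f=\Big(\frac{w}{1-w}\Big)^{\frac2{n-2}},$$
is Ricci flat. The function $f$ is not constant, because the flux of $\psi_j$ through $\Sh$ has size $(n-2)\omega C_j$ and does not tend to zero. By Lemma \ref{lem-conf}, after a translation $f=\frac\lambda2|F|^2$ with $\lambda>0$. Therefore, for some $m'>0$,
$$w^{-1}=1+f^{\frac{2-n}2}=1+\tfrac{m'}2|F|^{2-n}.$$
Moreover $w=\frac12$ on $\Sh$, and $w>\frac12$ on $D$ by the maximum principle. So $F$ is an isometric immersion of $(\Omega,g)$ into $\M_{m'}$ that sends $\Sh$ to the horizon and $D$ to its complement.

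Each component of $\Sh$ covers the horizon, which is simply connected, and so is mapped onto it diffeomorphically. Collars of two components would have overlapping images, whereas $F$ is injective on $D$. Hence $\Sh$ is connected and $F$ is an embedding of $\Omega$. Comparing areas gives $m'=m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
If $\Omega$ embeds as stated, then $\M_m$ is a horizon-free extension, so $\m_B(\Omega)=m$. For the converse, it suffices to show that every sequence of horizon-free extensions is nondegenerate.

We use three standard facts. Sets of least perimeter containing a smooth compact obstacle exist, since large coordinate spheres are barriers. On compact subsets of $\Omega$ they satisfy density estimates independent of $j$, so $L^1$ convergence implies local Hausdorff convergence of their boundaries. Finally, a locally minimizing boundary that touches a component of $\Sh$ coincides with it in a neighborhood, by the strong maximum principle \cite{SW}. In particular, a minimizer of $\A$ in $M_j$ is empty, so $\A\ge|\Sh|$.

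Let $\A(E_j)\to|\Sh|$. A subsequence of $E_j\cap\Omega$ converges to a set $E$ that minimizes $\A$ under compactly supported changes in $\Omega$. We must show that $E=\emptyset$.

Suppose first that $\Sh=\emptyset$. Then $E$ has no boundary, so it is $\emptyset$ or $\Omega$. In the second case, the coarea formula yields sets containing a fixed ball $B\Subset\Omega$ with perimeter tending to zero. The boundary of a minimizer among sets containing $B$ must touch $\p B$, because $M_j$ is horizon-free. The density estimate then bounds its area from below, a contradiction.

Now let $S$ be a component of $\Sh$, and let $d$ be the distance to $S$. By the maximum principle, either $E$ is empty near $S$, or it contains a collar of $S$. Suppose the latter. For each small $\delta>0$, let $E_j^\delta$ minimize $\A$ among sets containing $\{d<\delta\}$. By the coarea formula, $\A(E^\delta_j)\to|\Sh|$. As $M_j$ is horizon-free, $\p E_j^\delta$ meets $\{d=\delta\}$. A subsequential limit $E^\delta$ is therefore locally minimizing in $\Omega$ with no collar constraint. It contains $\{d<\delta\}$, and its boundary meets $\{d=\delta\}$.

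Let $\delta\to0$. A subsequential limit of $E^\delta$ is locally minimizing and its boundary touches $S$, so it is empty on some collar $\{d<2\delta_1\}$. For some small $\delta$, then, $\p E^\delta$ misses $\{d=\delta_1\}$. Its part in $\{\delta\le d<\delta_1\}$ is a nonempty closed minimal hypersurface in the interior of $\Omega$. This is impossible, because $\Omega$ has a horizon-free extension.

Thus $E$ is empty near $\Sh$, and $\p E\supset\Sh$. By lower semicontinuity $\p E$ has area at most $|\Sh|$, so it has no other part in $\Omega$. As $\Omega$ is connected, $E=\emptyset$.
\end{proof}

For the last assertion of Theorem \ref{thm-outer} we must compare areas outside $\Omega$. The next lemma is essentially contained in \cite{DS}. We include a proof of the form we need.

\begin{lemm}\label{lem-ds}
Let $(X_j,h_j)$ be smooth asymptotically flat $3$-manifolds without boundary, with $R\ge0$ and with mass $\m_j\to0$ in a distinguished end. There are domains $Y_j$ containing this end and no other, with compact boundary, and immersions $x_j:Y_j\to\R^3$ asymptotic to coordinates at infinity, such that
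$$|\p Y_j|+\sup_{Y_j}|x_j^*g_0-h_j|+\int_{Y_j}|\nabla^2x_j|^2+\int_{\R^3}|N_j-1|\longrightarrow0 .$$
Here $N_j(y)$ is the number of preimages of $y$.
\end{lemm}

\begin{proof}
Drop the index. Work in the exterior region of the end, whose boundary has area at most $16\pi\m^2$ by the RPI. By \cite{BKKS}, the harmonic coordinates $x^a$ with Neumann boundary condition satisfy $\int|\nabla^2x^a|^2/|\nabla x^a|\le16\pi\m$. Put $T=|x^*g_0-h|^2$. On $\{T<\frac14\}$ the map $x$ is an immersion, and $\int|\nabla^2x|^2+|\nabla T|^2\le C\m$ there.

Fix a small $\epsilon>0$. Let $\eta\in[0,1]$ be a cutoff function of $T$, equal to $1$ on $\{\epsilon\le T\le2\epsilon\}$ and supported in $\{\epsilon/2<T<3\epsilon\}$. Apply the Euclidean $L^1$ Sobolev inequality to the push-forward of $\eta^4$, obtained by summing over preimages. This gives
$$\Big(\int\eta^6\Big)^{2/3}\le C\Big(\int\eta^6\Big)^{1/2}\Big(\int|\nabla\eta|^2\Big)^{1/2}+C\m^2 .$$
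Hence $\Vol\{\epsilon\le T\le2\epsilon\}\le C_\epsilon\m^3$. By the coarea formula, some regular level $\{T=s\}$ with $s\in(\epsilon,2\epsilon)$ has area at most $C_\epsilon\m^2$. Let $Y$ be the unbounded component of $\{T<s\}$. The integer-valued function $N-1$ has compact support and total variation at most $C|\p Y|$, so $\int|N-1|\le C|\p Y|^{3/2}$. It remains to let $\epsilon=\epsilon_j\to0$ slowly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-outer}]
Glue $\bar\Omega$ to exteriors as in the definition of $\m_{out}$, obtaining extensions $(M_j,g_j)$ with a corner along $\Sigma$. Since $\Sigma$ is outer-minimizing, submodularity of perimeter gives $\A(E\cap\Omega)\le\A(E)$. As $\Sh$ is empty or strictly outer-minimizing in the compact manifold $\bar\Omega$, the sequence is nondegenerate. Theorem \ref{thm-input} now gives $\m_{out}\ge m$, and Theorem \ref{thm-seq} gives the first assertion. The ``if'' part of the second assertion follows by using the exterior in $\M_m$.

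Let $n=3$ and $\m(g_j)\to m$. Keep the notation $X_j,w_j,h_j,C_j,F$ from the proof of Theorem \ref{thm-seq}. Smoothing the corners of $g_j[w_j+\sigma_j(1-w_j)]$, with $\sigma_j\to0$ fast enough, gives metrics to which Lemma \ref{lem-ds} applies. Their ratios to $h_j$ tend to $1$ uniformly on $M_j$, and they converge smoothly to $h$ on compact subsets of $\Omega\setminus\Sh$.

By (c) and the relative isoperimetric inequality, $\Vol(\Omega\setminus Y_j)\to0$. The components of $1_{Y_j}dx_j$ in the parallel coframe $dF$ have total variation tending to zero on compact subsets of $\Omega\setminus\Sh$. So, after composing $x_j$ with orthogonal maps, $1_{Y_j}(dx_j-dF)\to0$ in $L^1(\Omega)$. Translate $x_j$ so that each component of $x_j-F$ has median zero on $\Omega\cap Y_j$. The Poincar\'e inequality, applied to bounded truncations of these components extended by zero, shows that
\be\label{eq-measure}
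x_j\to F\quad\text{in measure on }\Omega .
\ee

Next we identify the conformal factor. Let $u_j=\min(w_j^{-1},2)-1$, so that $g_j=h_j[1+u_j]$ on $M_j$. Let $\bar u_j$ be the push-forward of $u_j|_{Y_j}$ by $x_j$. We claim that, along a subsequence,
\be\label{eq-u}
\bar u_j\to\frac m{2|y|}\quad\text{in }L^1_{loc}(\{|y|>m/2\}).
\ee
This is trivial if $m=0$. If $m>0$, then $C_j\to m$ by \eqref{eq-cap} and $\m(h_j)\ge0$. The coarea formula gives
$$\int|\nabla u_j|^2_{h_j}\,dv_{h_j}=\int_{M_j}w_j^{-2}|\nabla w_j|^2\,dv_{g_j}=2\pi C_j\longrightarrow2\pi m .$$
The boundary $\p Y_j$ and the set $\{N_j\ge2\}$ contribute $o(1)$ to the total variation of $\bar u_j$. Hence a subsequence converges in $L^1_{loc}$ to a function $u$ with $\int|\nabla u|^2\le2\pi m$. The Sobolev inequality for the push-forward of $u_j^4$, used as in Lemma \ref{lem-ds}, bounds $\int_{Y_j}u_j^6$. Thus $u\in L^6(\R^3)$. By \eqref{eq-measure}, $u=m/(2|y|)$ on $F(\Omega)$, so $u=1$ on the sphere $\{|y|=m/2\}$. Among $L^6$ functions outside this sphere with boundary value $1$, the least energy is $2\pi m$, and it is attained only by $m/(2|y|)$. This proves \eqref{eq-u}.

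Let $\zeta\in C_c^\infty(\R^3)$, with $0\le\zeta\le1$, be equal to $1$ near $\overline{F(\Omega)}$ and, if $m>0$, near the ball $\{|y|\le m/2\}$. Define $\zeta_j$ on $M_j$ as $\zeta\circ x_j$ on $Y_j$ and as $1$ elsewhere. By \eqref{eq-measure}, $1-\zeta_j\to0$ in $BV(\Omega)$, so its trace on $\Sigma$ tends to zero in $L^1$. Redefining $\zeta_j$ to be $1$ on $\Omega$ therefore changes its total variation by $o(1)$. Since $\Sigma$ is outer-minimizing, the coarea formula, Lemma \ref{lem-ds} and \eqref{eq-u} give
$$|\Sigma|\le\liminf_{j\to\infty}\int_{M_j}|\nabla\zeta_j|\,dv_{g_j}\le\int_{\R^3}\Big(1+\frac m{2|y|}\Big)^4|\nabla\zeta|\,dy .$$
It follows that every surface in $\M_m$ enclosing a neighborhood of $\overline{F(\Omega)}$ has area at least $|\Sigma|$.

The map $F$ is a local isometry for $g$, which is smooth up to $\Sigma$. So it extends to a smooth isometric immersion of $\bar\Omega$. As $F$ is open and injective on $\Omega$, the set $F(\Sigma)$ is disjoint from $F(\Omega)$. If two points of $\Sigma$ had the same image, the two sheets would be tangent there, with opposite outward normals. Adding a ball of small radius $\rho$ at that point would cover area at least $(2\pi-o(1))\rho^2$ of $\Sigma$ and create only $O(\rho^3)$ of new boundary. A small neighborhood of the resulting set would have boundary area less than $|\Sigma|$, which is impossible. Therefore $F$ embeds $\bar\Omega$, and $F(\Sigma)$ is outer-minimizing.
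\end{proof}

\end{document}
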